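\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Hph}{H_{\mathrm{ph}}}
\newcommand{\Gr}{G_{\mathrm{res}}}
\newcommand{\ev}{\mathbf e}
\newcommand{\qv}{\mathbf q}
\newcommand{\EE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\WW}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\GG}{\mathcal G}

\begin{document}

\title[Laser Trapping and Cooling from Quantum Electrodynamics]{Optical Lattices, Magneto-Optical Traps and Laser Cooling from Non-Relativistic Quantum Electrodynamics}
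\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a neutral Coulomb atom with a moving nucleus, minimally coupled to the quantized electromagnetic field and illuminated by laser beams in a general quasi-classical state. We prove that, as the fine structure constant tends to zero, the atom obeys the master equation on which the theory of laser cooling and trapping is built. We use no infrared cut-off and no dipole, rotating wave, few-level or Markov approximation. For coherent beams we approximate in norm the full wave function, including all emitted photons. For off-resonant beams the limit is the Schr\"odinger equation with the optical lattice potential. For six resonant beams and a quadrupole magnetic field we prove, in the regime of low intensity and small recoil, that the atom is trapped and relaxes to the Gibbs distribution at the Doppler temperature.
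\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cold atom experiments use light in two ways. Beams tuned far from every atomic line exert conservative forces, and their standing waves form optical lattices \cite{BDZ}. Beams tuned just below a line exert friction \cite{HS}, and together with a weak inhomogeneous magnetic field they form a magneto-optical trap \cite{Raab}. The first situation is described by the Schr\"odinger operator
\begin{equation}\label{eq:lattice}
 -\frac{1}{2M}\Delta_X-\frac14\,\mathsf a(\omega)\,|\EE(X)|^2
\end{equation}
for the center of mass, where $\EE$ is the electric amplitude of the laser and $\mathsf a(\omega)$ the polarizability of the atom. The second is described by a Lindblad equation for the internal and translational degrees of freedom. From it one formally obtains a Fokker--Planck equation and the Doppler limit $k_{\rm B}T=\hbar\Gamma/2$, where $\Gamma$ is the width of the line \cite{WI,GA,DCT,CWD}. The usual derivations keep a few atomic levels, make the dipole and rotating wave approximations, and assume that the vacuum has no memory.

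Correggi and Falconi \cite{CF} posed the problem of justifying such traps and lattices from a Hamiltonian in which the field is quantized. They studied the \emph{quasi-classical limit}, where the field becomes macroscopic and the particles stay quantum, and obtained from Nelson-type models potentials that are linear in the field. The analysis was extended to minimal coupling in \cite{CFO19}, and to the dynamics of general states in \cite{CFO23}; see also \cite{GNV}. In these works the coupling to the vacuum disappears in the limit, and the particles evolve unitarily in each configuration of the classical field. For a neutral atom in a light wave, however, the first order interaction oscillates at the optical frequency. The potential in \eqref{eq:lattice}, the friction and the temperature are second order effects. They appear on a much longer time scale, on which spontaneous emission matters.

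This longer scale is that of the weak coupling limit of Davies \cite{Dav}, which was extended to the state of the reservoir in \cite{AFL,DDR}. Finite level systems driven by classical light are treated in \cite{BPW}, and a heavy lattice particle with internal levels in a thermal field in \cite{DRF}. For Coulomb systems in non-relativistic QED without lasers, the exponential decay of excited states is known when the nucleus is fixed \cite{BFS,HHH}. Emission rates for moving nuclei are known for times much shorter than the lifetime \cite{TW}. Markov approximations and Rabi cycles are derived in \cite{AmN} for a simplified Pauli--Fierz operator. To our knowledge, neither \eqref{eq:lattice} nor laser cooling has been derived from the standard Hamiltonian of an atom and the radiation field. This is what we do here.

We use atomic units and denote by $\alpha$ the fine structure constant. The atom consists of a nucleus ($j=0$, charge $e_0=N$, mass $m_0$) and $N$ electrons ($e_j=-1$, $m_j=1$). The Hamiltonian is
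\begin{equation}\label{eq:H}
\boxed{H=\sum_{j=0}^N\frac{\big(p_j-e_j\alpha^{3/2}A(\alpha x_j)-e_j\alpha^2A_0(\alpha x_j)\big)^2}{2m_j}+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}+\Hph .}
\end{equation}
Here $A$ is the quantized vector potential, with an ultraviolet cut-off, and $\Hph$ is the photon energy. The field $A_0$ is divergence free and bounded with all its derivatives, and it produces the static magnetic field $\alpha^3B$, $B=\operatorname{curl}A_0$. The lasers enter only through the initial state. We let
\begin{equation}\label{eq:scaling}
\boxed{\alpha\to0,\qquad m_0+N=M/\alpha,\qquad t=\tau/\alpha^3 .}
\end{equation}
In this regime the recoil energy, the line widths and the Lamb and Zeeman shifts are all of order $\alpha^3$. For physical hydrogen $M\approx13$. We prove the following results.
\begin{enumerate}
\item \textbf{Master equation} (Sect.~\ref{sec:master}): for general quasi-classical states of the beams, the state of the atom converges in trace norm to an average of solutions of the master equation of laser cooling. All its coefficients are computed from \eqref{eq:H}.
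\item \textbf{Optical lattices} (Sect.~\ref{sec:lattice}): off resonance, this equation reduces to the unitary dynamics generated by \eqref{eq:lattice}.
\item \textbf{Emitted light} (Sect.~\ref{sec:norm}): for coherent beams, the full wave function is close in norm to an explicit superposition of quantum jump histories.
\item \textbf{Magneto-optical trap} (Sect.~\ref{sec:mot}): in the six-beam configuration, at low intensity and large $M$, the atom relaxes to the Gibbs distribution of a harmonic trap at the Doppler temperature.
\end{enumerate}

The known weak coupling theorems do not apply to \eqref{eq:H}. The coupling is unbounded and contains a quadratic term, the atom can be ionized, and the field correlations are not integrable in time uniformly in the position of the atom. We therefore do not expand the true evolution. We build an approximate solution out of the limit dynamics, and we show that on this vector the annihilation operators act as explicit operators on the atom (Lemma~\ref{lem:abs}). The remaining errors contain only creation operators and are removed by a dressing of second order. The ansatz goes back to Mollow \cite{Mol} (see also \cite{HP,DCM}), and its embedding in Fock space is modelled on \cite{DDR}. Dressing the atom by virtual photons is also the main tool of \cite{TW}. The use of correctors, both there and in the kinetic limit, follows the method of \cite{Kur}.

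\section{Main Results}

We first complete the definition of the model. Put $\lambda:=\alpha^{3/2}$. A photon is labelled by its frequency $\omega>0$ and by $n\in\mathbb S:=S^2\times\{1,2\}$, that is, by a direction, also written $n$, and a real polarization vector $\ev_n$. The field lives in the symmetric Fock space $\mathscr F(\mathfrak h)$ over $\mathfrak h=L^2(\R_+\times\mathbb S,\dd\omega\,\dd n)$, with vacuum $\Omega$ and number operator $\mathcal N$, and
\[
 A(x)=\int\dd\omega\,\dd n\;g(\omega)\,\ev_n\big(e^{-i\omega n\cdot x}a^\dagger(\omega,n)+\text{h.c.}\big),\qquad g(\omega)=\frac{\sqrt\omega\,\chi(\omega)}{2\pi}.
\]
The cut-off $\chi$ is real, smooth and compactly supported. It equals $1$ near all the Bohr and laser frequencies introduced below. For small $\alpha$, the Kato--Rellich theorem shows that $H$ is self-adjoint on the domain of the uncoupled operator.

Let $x_{\rm cm}$ be the center of mass, and set $X=\alpha x_{\rm cm}$, $P=-i\nabla_X$, $y_j=x_j-x_{\rm cm}$. The Hilbert space of the atom is $L^2(\R^3_X)\otimes\mathscr H_{\rm int}$. Here $\mathscr H_{\rm int}$ is $L^2(\R^{3N})$, in the variables $x_j-x_0$, or any of its permutation symmetry sectors. The uncoupled atom has the Hamiltonian $\lambda^2P^2/2M+h$, where $h$ acts on $\mathscr H_{\rm int}$. We put
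\[
 v_j=i[h,y_j],\qquad d=\sum_je_jy_j,\qquad J=i[h,d],\qquad \kappa=\sum_j\frac{e_j^2}{m_j},
\]
so that
\begin{equation}\label{eq:kin}
 \alpha x_j=X+\alpha y_j,\qquad \frac{p_j}{m_j}=v_j+\frac{\alpha^2P}{M},\qquad [d_i,[h,d_k]]=\kappa\,\delta_{ik}.
\end{equation}

The operator $h$ depends on $\alpha$ through $m_0$, and $h=h_0+O(\alpha)$ as maps $H^2\to L^2$, where $h_0$ describes the atom with a fixed nucleus. We select the lowest discrete eigenvalues $E_0<\dots<E_{a_*}$, with projections $\Pi_a$, and put $\Pi=\sum_a\Pi_a$. The set of Bohr frequencies $E_b-E_a>0$ is denoted by $\mathcal B$. We assume that
\begin{equation}\tag{\textbf A1}\label{A1}
 \text{these eigenvalues of $h_0$ and their Bohr frequencies do not split for small $\alpha>0$.}
\end{equation}
This always holds for hydrogen, and it holds for any atom in the absence of accidental degeneracies. All objects built from $h$ then converge as $\alpha\to0$. We do not display their dependence on $\alpha$.

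The beams $l=1,\dots,\ell$ have fixed directions $n_l$, unit polarizations $u_l\in\C^3$ orthogonal to $n_l$, and distinct wave vectors $k_l=\omega_ln_l$. They are of two kinds. A \emph{trapping} beam has a fixed frequency $\omega_l$, and we put $\lambda_l=1$. A \emph{resonant} beam has $\omega_l=\nu_l+\lambda^2\delta_l$, with $\nu_l\in\mathcal B$ and a fixed detuning $\delta_l\in\R$, and we put $\lambda_l=\lambda$. Let $\sigma_{\rm p}$ denote the set of eigenvalues. We assume that at $\alpha=0$, for all $a\le a_*$, all trapping frequencies $\omega,\omega'$ and all $\nu_l$,
\begin{equation}\tag{\textbf A2}\label{A2}
\begin{gathered}
 E_a\pm\omega\notin\sigma(h_0),\qquad E_a\pm\omega\pm\omega'\notin\sigma_{\rm p}(h_0)\setminus\{E_a\},\\
 E_a+\nu_l\notin\sigma_{\rm p}(h_0)\setminus\{E_0,\dots,E_{a_*}\},
\end{gathered}
\end{equation}
with all choices of signs. The energies in the last two conditions may lie in the ionization continuum.

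Beam $l$ occupies the normalized mode
\[
 f_l(\omega,n)=-ic_l\,(\ev_n\cdot u_l)\,\mathbf 1\{|\omega n-k_l|<\alpha^5\},\qquad c_l>0 .
\]
These modes are orthonormal for small $\alpha$. We define quasi-classical parameters $\varepsilon_l$ and, for $z\in\C^\ell$, coherent states by
\[
 \sqrt{\varepsilon_l}=\frac{2\omega_l}{\lambda_l}\Big|\int\dd\omega\,\dd n\,g\,\ev_nf_l\Big|,\qquad
 f_z=\sum_l\frac{z_lf_l}{\sqrt{\varepsilon_l}},\qquad \Xi(z)=\WW(f_z)\Omega,
\]
where $\WW(f)=e^{a^\dagger(f)-a(f)}$. The integral is of order $\alpha^{15/2}$, so $\varepsilon_l\to0$. With this normalization, $\lambda_lz_l$ is the electric amplitude of beam $l$.

The initial state of the field is a density matrix $\varrho_\alpha$ on $\mathscr F(\operatorname{span}\{f_l\})\subset\mathscr F(\mathfrak h)$. Its Husimi measure is $\dd\mu_\alpha(z)=\langle\Xi(z),\varrho_\alpha\Xi(z)\rangle\prod_l\dd^2z_l/(\pi\varepsilon_l)$, and we assume that
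\begin{equation}\tag{\textbf A3}\label{A3}
 \sup_\alpha\int\dd\mu_\alpha(z)\,|z|^2<\infty,\qquad \mu_\alpha\to\mu\quad\text{weakly}.
\end{equation}
The first condition says that mode $l$ contains $O(1/\varepsilon_l)$ photons, and it implies the second along a subsequence. The limit $\mu$ is the Wigner measure used in \cite{AN,CF}.

\subsection{Master equation}\label{sec:master}

The effective dynamics acts on $L^2(\R^3)\otimes\operatorname{Ran}\Pi$. For $\nu\in\mathcal B$ let
\[
 D_\nu=\sum_{E_b-E_a=\nu}\Pi_a\,d\,\Pi_b,\qquad L_\nu(n)=\sqrt{\frac{\nu^3}{2\pi}}\;e^{-i\nu n\cdot X}\,\ev_n\cdot D_\nu .
\]
The operator $L_\nu(n)$ describes the emission of a photon together with the recoil of the atom. For a trapping frequency $\omega$ let $\EE_\omega(X)=\sum_{\omega_l=\omega}z_lu_le^{ik_l\cdot X}$. The light shift, the Lamb shift and the magnetic moment are
\begin{align*}
 V_z&=-\frac14\sum_{\omega,a}\Pi_a\Big[(d\cdot\overline{\EE_\omega})\frac1{h-E_a-\omega}(d\cdot\EE_\omega)+(d\cdot\EE_\omega)\frac1{h-E_a+\omega}(d\cdot\overline{\EE_\omega})\Big]\Pi_a,\\
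 \Lambda&=\frac1\pi\sum_a\mathrm{p.v.}\!\int_0^\infty\dd\omega\,\omega\chi^2\;\Pi_a\Big[\kappa+\frac23\,J\cdot\frac1{E_a-h-\omega}J\Big]\Pi_a,\\
 \mathfrak m&=\frac12\sum_{a,j}e_j\,\Pi_a\,(y_j\times v_j)\,\Pi_a .
\end{align*}
We set
\begin{align}
 \mathcal H_z(\tau)&=\frac{P^2}{2M}+\Lambda+V_z(X)-B(X)\cdot\mathfrak m-\frac12\sum_{l\ \rm res.}\big(z_le^{i(k_l\cdot X-\delta_l\tau)}u_l\cdot D_{\nu_l}^*+\text{h.c.}\big),\label{eq:Heff}\\
 K(\tau)&=\mathcal H_z(\tau)-\frac i2\sum_\nu\int\dd n\,L_\nu(n)^*L_\nu(n).\notag
\end{align}
The master equation is
\begin{equation}\label{eq:master}
 \boxed{\partial_\tau\gamma=-i\big(K(\tau)\gamma-\gamma K(\tau)^*\big)+\sum_\nu\int\dd n\,L_\nu(n)\,\gamma\,L_\nu(n)^* .}
\end{equation}
It is a bounded perturbation of the free evolution, so it has unique mild solutions, and they have constant trace. Let $\gamma$ be a density matrix on $L^2(\R^3)\otimes\operatorname{Ran}\Pi|_{\alpha=0}$. We denote by $\gamma_z(\tau)$ the solution with initial value $\gamma$ and with all coefficients taken at $\alpha=0$. We compare it with the true state of the atom, from which the fast internal oscillation is removed:
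\[
 \gamma^\alpha(\tau)=e^{ith}\,\tr_{\mathscr F}\big[e^{-itH}(\gamma\otimes\varrho_\alpha)e^{itH}\big]\,e^{-ith},\qquad t=\tau/\alpha^3 .
\]

\begin{thm}[Effective dynamics]\label{thm:master}\mbox{}\\
Assume \eqref{A1}, \eqref{A2} and \eqref{A3}. Then, for every $\tau_0<\infty$,
\begin{equation}
 \boxed{\lim_{\alpha\to0}\ \sup_{0\le\tau\le\tau_0}\Big\|\gamma^\alpha(\tau)-\int\dd\mu(z)\,\gamma_z(\tau)\Big\|_{\rm tr}=0 .}
\end{equation}
\end{thm}

In particular, the probability that the atom is ionized or leaves the selected levels tends to zero.

\begin{remark}[Role of the classical measure]\mbox{}\\
As in \cite{CFO23}, $\mu$ averages the evolved states. The dissipation in \eqref{eq:master} does not come from this average. It is caused by the modes that are initially empty, and it is present also when $\mu$ is a point mass.
\end{remark}

\subsection{Optical lattices}\label{sec:lattice}

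Take $a_*=0$ and suppose that $E_0$ is simple. Its eigenvector $\varphi_0$ is then rotation invariant. There are no jump operators, $\mathfrak m=0$, and $\Lambda$ is a constant. Theorem~\ref{thm:master} takes the following form.

\begin{corollary}[Optical potential]\label{cor:lattice}\mbox{}\\
Assume \eqref{A2} and \eqref{A3}, let all beams be trapping, and let the atom start in the internal state $\varphi_0$. Then $\gamma^\alpha(\tau)\to\int\dd\mu(z)\,e^{-i\tau\mathcal H_{\rm eff}(z)}\gamma\,e^{i\tau\mathcal H_{\rm eff}(z)}$ in trace norm, where
\begin{equation}
 \boxed{\mathcal H_{\rm eff}(z)=-\frac{\Delta_X}{2M}-\frac14\sum_\omega\mathsf a(\omega)|\EE_\omega(X)|^2}
\end{equation}
and
\[
 \mathsf a(\omega)=\frac23\sum_{i=1}^3\Big\langle d_i\varphi_0,\frac{h_0-E_0}{(h_0-E_0)^2-\omega^2}\,d_i\varphi_0\Big\rangle .
\]
\end{corollary}

For a single frequency, \eqref{A2} allows every $\omega$ below the ionization energy outside a countable set. Two opposite coherent beams with the same polarization and amplitude $z$ give the potential $-\mathsf a(\omega)|z|^2\cos^2(k\cdot X)$. If the two beams are in number states instead, $\mu$ is uniform in their phases, and the lattice acquires a uniformly distributed offset.

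\subsection{The emitted light}\label{sec:norm}

Let $\UU(\tau,\sigma)$, $\tau\ge\sigma$, be the contractive propagator of $i\partial_\tau u=K(\tau)u$. Fix a smooth function $0\le\zeta\le1$ with $\zeta(0)=1$, such that the translates $\zeta(\cdot-\nu)$, $\nu\in\mathcal B$, have disjoint compact supports in $(0,\infty)$. An emission at time $\sigma$ is described by
\[
 \mathsf b(\sigma)=\frac1{\lambda\sqrt{2\pi}}\sum_\nu\int\dd\omega\,\dd n\;\zeta(\omega-\nu)\,e^{i(\omega-\nu)\sigma/\lambda^2}L_\nu(n)\,a^\dagger(\omega,n).
\]
With $H_0=h+\Hph$ and $\tau=\lambda^2t$, the \emph{quantum jump state} is
\begin{multline}\label{eq:Phi}
 \Phi(t)=e^{-itH_0}\sum_{m\ge0}\ \int_{0<\sigma_1<\dots<\sigma_m<\tau}\dd\sigma_1\cdots\dd\sigma_m\\
 \UU(\tau,\sigma_m)\,\mathsf b(\sigma_m)\,\UU(\sigma_m,\sigma_{m-1})\cdots\mathsf b(\sigma_1)\,\UU(\sigma_1,0)\;\Pi\psi\otimes\Omega .
\end{multline}

\begin{thm}[Norm approximation]\label{thm:norm}\mbox{}\\
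Assume \eqref{A1} and \eqref{A2}, and let $\psi\in L^2(\R^3)\otimes\operatorname{Ran}\Pi|_{\alpha=0}$. Then, for every $\tau_0<\infty$ and uniformly for $z$ in compact sets,
\begin{equation}
 \boxed{\lim_{\alpha\to0}\ \sup_{0\le t\le\tau_0/\alpha^3}\big\|e^{-itH}\psi\otimes\Xi(z)-\WW(e^{-it\omega}f_z)\,\Phi(t)\big\|=0 .}
\end{equation}
\end{thm}

The vector \eqref{eq:Phi} therefore predicts correctly every bounded observable of the atom and the light. This includes the correlations between the emitted photons and their entanglement with the recoiling atom.

\subsection{Magneto-optical trap}\label{sec:mot}

We now take hydrogen with $a_*=1$, so that $\nu=3/8$ is the Lyman-$\alpha$ frequency. We use only resonant beams, and \eqref{A2} holds because $E_1+\nu>0$. We identify the $2p$ level with $\C^3$ through its Cartesian basis. The angular momentum acts there by the spin one matrices $\mathbf S=(S_1,S_2,S_3)$. Let $d_0=\langle1s|d_i|2p_i\rangle\in\R\setminus\{0\}$, and let $\Gamma=\frac43\nu^3d_0^2$ be the line width. By rotation invariance $\Lambda$ takes scalar values $\Lambda_{1s}$ and $\Lambda_{2p}$ on the two levels.

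Let $b$ be the curl of a divergence free field that is bounded with all its derivatives, and suppose that
\[
 b(0)=0,\qquad\nabla b(0)=\operatorname{diag}(\beta_1,\beta_2,\beta_3),\qquad\beta_i\ne0 .
\]
For instance, the curl of $(\sin x_2\sin x_3,-\sin x_1\sin x_3,0)$ has the usual quadrupole gradient $(1,1,-2)$. Given an amplitude $s>0$ and a detuning $\delta<0$, we choose $B(X)=2b(s^2X/M)$ and six circularly polarized beams along the coordinate axes:
\begin{equation}\label{eq:beams}
 n_l=\pm\hat x_i,\qquad S_iu_l=\pm\operatorname{sgn}(\beta_i)\,u_l,\qquad z_l=-\frac{2s}{d_0},\qquad\delta_l=\delta+\Lambda_{2p}-\Lambda_{1s}.
\end{equation}
The phases of the $u_l$ are arbitrary. We observe the atom in the macroscopic variables
\[
 \mathsf x=\frac{s^2X}{\sqrt M},\qquad\mathsf p=\frac P{\sqrt M},\qquad\mathsf t=\frac{s^2\alpha^3t}{M}.
\]
It starts in the state $1s$ at an arbitrary point $(\mathsf x_0,\mathsf p_0)\in\R^6$: for any normalized $\psi_0\in L^2(\R^3)$,
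\[
 \psi=e^{i\sqrt M\mathsf p_0\cdot X}\,\psi_0\big(X-\sqrt M\,\mathsf x_0/s^2\big)\otimes|1s\rangle,\qquad\Psi_{\mathsf t}=e^{-itH}\psi\otimes\Xi(z).
\]
Finally, define
\begin{equation}\label{eq:doppler}
 \boxed{\Theta=\frac{\delta^2+\Gamma^2/4}{2|\delta|},}\qquad\varkappa=\frac{4\nu^2\Gamma|\delta|}{(\delta^2+\Gamma^2/4)^2},\qquad U(\mathsf x)=\frac\varkappa{2\nu}\sum_i|\beta_i|\,\mathsf x_i^2 .
\end{equation}

\begin{thm}[Trapping and cooling]\label{thm:mot}\mbox{}\\
Let $F\in C_c^\infty(\R^6)$, and let $F^{\rm W}(\mathsf x,\mathsf p)$ be its Weyl quantization. Then, for every $\mathsf t\ge0$,
\begin{equation}\label{eq:mot}
 \boxed{\lim_{M\to\infty}\lim_{s\to0}\lim_{\alpha\to0}\big\langle\Psi_{\mathsf t},F^{\rm W}(\mathsf x,\mathsf p)\Psi_{\mathsf t}\big\rangle=\mathbb E\,F(\mathsf x_{\mathsf t},\mathsf p_{\mathsf t}).}
\end{equation}
Here $(\mathsf x_{\mathsf t},\mathsf p_{\mathsf t})$ starts at $(\mathsf x_0,\mathsf p_0)$ and solves, with a standard Brownian motion $\mathsf w$,
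\begin{equation}\label{eq:langevin}
 \dd\mathsf x=\mathsf p\,\dd\mathsf t,\qquad\dd\mathsf p=-\big(\nabla U(\mathsf x)+\varkappa\,\mathsf p\big)\dd\mathsf t+\sqrt{2\varkappa\Theta}\,\dd\mathsf w .
\end{equation}
As $\mathsf t\to\infty$, the right side of \eqref{eq:mot} converges to the mean of $F$ in the probability density proportional to $\exp\big(-(\mathsf p^2/2+U(\mathsf x))/\Theta\big)$.
\end{thm}

The physical temperature is $\alpha^3\Theta$ and the physical line width is $\alpha^3\Gamma$. The minimum of $\Theta$ is $\Gamma/2$, attained at $\delta=-\Gamma/2$, and this is the Doppler limit. The harmonic potential that \cite{CF} associates with a magneto-optical trap thus comes with a friction and a noise, and all three are determined by \eqref{eq:H}.

\begin{remark}[Scope]\mbox{}\\
The results concern a single atom, without spin couplings and with a fixed ultraviolet cut-off. We give no rate of convergence, and the limits in \eqref{eq:mot} are taken in the order shown.
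\end{remark}

\section{Proofs}

\subsection{Preliminaries}

In Sects.~3.1--3.3 we fix $\tau_0$ and a compact set of amplitudes $z$. Constants are uniform in $z$, in small $\alpha$, and in $0\le\tau=\lambda^2t\le\tau_0$. With $|y|^2=\sum_j|x_j-x_0|^2$ and $q\in\mathbb N$, let
\[
 \|\Psi\|_q=\big\|\langle y\rangle^q(1-\Delta_{\rm int})(1+X^2+P^2)^{q/2}(1+\mathcal N)^{q/2}\Psi\big\| .
\]
We write $\Psi=\OO(r)$ if $\|\Psi\|_q\le C_qr$ for every $q$, while $O(r)$ refers to the Hilbert space norm. If $\Psi=\Pi\Psi$, the first two factors can be dropped at the cost of a constant, by Lemma~\ref{lem:CT}.

For $f\in\mathfrak h$ with bounded support, let
\[
 \cA_f(t,x)=2\operatorname{Re}\int\dd\omega\,\dd n\,g\,\ev_ne^{i\omega(n\cdot x-t)}f .
\]
Let $H(f,t)$ be the operator \eqref{eq:H} with $A$ replaced by $A+\cA_f(t)$. The Weyl operators $\WW(e^{-it\omega}f)=e^{-it\Hph}\WW(f)e^{it\Hph}$ preserve the domain of $H$ and shift $A$ by $\cA_f(t)$. Hence
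\begin{equation}\label{eq:shift}
 (i\partial_t-H)\,\WW(e^{-it\omega}f)=\WW(e^{-it\omega}f)\,\big(i\partial_t-H(f,t)\big).
\end{equation}
By the choice of $f_l$ and $\varepsilon_l$, we have $|\cA_{f_z}|+|\partial_t\cA_{f_z}|\le C|z|$ for all $z$, and
\begin{equation}\label{eq:plane}
 \cA_{f_z}(t,x)=\cA^{\rm tr}(t,x)+\lambda\cA^{\rm res}(t,x)+O\big(\alpha^5(1+|t|+|x|)\big).
\end{equation}
Here $\cA^{\rm tr}$ and $\cA^{\rm res}$ are the sums of $\frac{z_lu_l}{2i\omega_l}e^{i(k_l\cdot x-\omega_lt)}+\text{c.c.}$ over the trapping and the resonant beams.

\begin{lemma}[Expansion of the Hamiltonian]\label{lem:exp}\mbox{}\\
With all fields evaluated at $X$, put
\begin{align*}
 W_1&=-J\cdot(A+\cA^{\rm tr}),\qquad W_{\rm s}=-J\cdot A_0,\qquad W_{\rm m}=-\sum_je_j\big[(y_j\cdot\nabla)(A+\cA^{\rm tr})\big]\cdot v_j,\\
 W_2&=\frac\kappa2(A+\cA^{\rm tr})^2-J\cdot\cA^{\rm res}-\sum_je_j\big[(y_j\cdot\nabla)A_0\big]\cdot v_j .
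\end{align*}
If $\Psi=\OO(1)$ lies in the domain of $\Hph$, then
\[
 H(f_z,t)\Psi=\Big(H_0+\lambda W_1+\alpha^2W_{\rm s}+\lambda\alpha W_{\rm m}+\lambda^2W_2+\lambda^2\frac{P^2}{2M}\Big)\Psi+O(\alpha^{7/2}).
\]
\end{lemma}

\begin{proof}
Let $\mathbb A_j=(\lambda A+\lambda\cA_{f_z}+\alpha^2A_0)(X+\alpha y_j)$. All fields are divergence free, so by \eqref{eq:kin} the interaction equals
\[
 -\sum_je_j\mathbb A_j\cdot\Big(v_j+\frac{\alpha^2P}M\Big)+\sum_j\frac{e_j^2}{2m_j}\mathbb A_j^2 .
\]
Insert \eqref{eq:plane} and apply Taylor's formula in $\alpha y_j$. Each derivative of $A$ is bounded by $C(1+\mathcal N)^{1/2}$. The largest omitted terms are the second order Taylor remainder, the term containing $P$, the product of $A_0$ with $A+\cA^{\rm tr}$, and the error in \eqref{eq:plane}. Each of them is of order $\lambda\alpha^2=\alpha^{7/2}$.
\end{proof}

For operator valued $G$ we write $a^\dagger(G)=\int G\,a^\dagger$ and $a(G)=\int G^*a$. The quantized part of $W_1$ is $a^\dagger(G)+a(G)$, with
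\[
 G(\omega,n)=-g(\omega)\,e^{-i\omega n\cdot X}\,\ev_n\cdot J .
\]
We define its resonant part by
\[
 \Gr=\sum_\nu G_\nu,\qquad G_\nu(\omega,n)=\frac i{\sqrt{2\pi}}\,\zeta(\omega-\nu)\,L_\nu(n).
\]
Since $\Pi_bJ\Pi_a=i(E_b-E_a)\Pi_b\,d\,\Pi_a$, we have
\begin{equation}\label{eq:Gres}
 \Pi_aG\Pi_a=0,\qquad\Pi_b\Gr(\omega,n)\Pi_a=\zeta(\omega-\nu)\,\Pi_bG(\nu,n)\Pi_a\quad\text{if }\nu=E_a-E_b>0 .
\end{equation}
The other blocks of $\Gr$ vanish.

\subsection{The quantum jump state}

Let $\mathfrak k=L^2([0,\tau_0]\times\mathcal B\times\mathbb S)$. We write $\xi=(\nu,n)$ and $L_\xi=L_\nu(n)$. A vector of $\mathscr F(\mathfrak k)$ is a function of finite sets of points $(\sigma_i,\xi_i)$, and its squared norm is computed by integrating over ordered times. The annihilation operator $b(\sigma,\xi)$ evaluates the function on the set enlarged by $(\sigma,\xi)$.

Let $u\in L^2(\R^3)\otimes\operatorname{Ran}\Pi\otimes\mathscr F(\mathfrak k)$ be supported on sets whose times are less than $\sigma$. We define $\VV(\tau,\sigma)u$ by adjoining any number $m\ge0$ of points with $\sigma<\sigma_1<\dots<\sigma_m<\tau$ and applying
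\[
 \UU(\tau,\sigma_m)L_{\xi_m}\UU(\sigma_m,\sigma_{m-1})\cdots L_{\xi_1}\UU(\sigma_1,\sigma).
\]
Put $\phi(\tau)=\VV(\tau,0)\,\Pi\psi\otimes\Omega$. Directly from the definition,
\begin{equation}\label{eq:markov}
 \phi(\tau)=\VV(\tau,\sigma)\phi(\sigma),\qquad b(\sigma,\xi)\phi(\tau)=\VV(\tau,\sigma)L_\xi\phi(\sigma)\qquad(\sigma<\tau),
\end{equation}
while $b(\sigma,\xi)\phi(\tau)=0$ for $\sigma>\tau$. The partial trace of $|\phi(\tau)\rangle\langle\phi(\tau)|$ over $\mathscr F(\mathfrak k)$ is the series obtained by iterating the last term of \eqref{eq:master}. It therefore solves \eqref{eq:master}, and in particular $\|\phi(\tau)\|=\|\Pi\psi\|$.

Define $I:\mathfrak k\to\mathfrak h$ by
\[
 (Iu)(\omega,n)=\sum_\nu\frac{\zeta(\omega-\nu)}{\lambda\sqrt{2\pi}}\int\dd\sigma\,e^{i(\omega-\nu)\sigma/\lambda^2}u(\sigma,\nu,n).
\]
By Plancherel's theorem and dominated convergence, $\|Iu\|\le\|u\|$ and $\|Iu\|\to\|u\|$ as $\alpha\to0$. The second quantization $\widehat I=\bigoplus_mI^{\otimes m}$ has the same two properties, and \eqref{eq:Phi} reads
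\begin{equation}\label{eq:PhiI}
 \Phi(t)=e^{-itH_0}\,\widehat I\,\phi(\tau).
\end{equation}
Thus $\psi\mapsto\Phi(t)$ is a contraction. By density, it suffices to prove Theorem~\ref{thm:norm} for $\psi$ of Schwartz class in $X$, which we assume from now on.

By Lemma~\ref{lem:dyson}, $\Phi(t)=\OO(1)$. Its photons have bounded frequencies, so it lies in the domain of $\Hph$. The sum in \eqref{eq:Phi} is the Dyson series for the generator $-iK(\tau)+\mathsf b(\tau)$, and it is continuously differentiable in each norm $\|\cdot\|_q$. Using $e^{-ith}L_\nu e^{ith}=e^{i\nu t}L_\nu$, we obtain the exact equation
\begin{equation}\label{eq:tri}
 i\partial_t\Phi=\big(H_0+\lambda\,a^\dagger(\Gr)+\lambda^2\widehat K(t)\big)\Phi,\qquad\widehat K(t)=e^{-ith}K(\lambda^2t)e^{ith}.
\end{equation}
It contains no annihilation operators. The next lemma shows that on $\Phi$ they can be replaced by operators on the atom.

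\begin{lemma}[Reabsorption]\label{lem:abs}\mbox{}\\
Let $f\in\mathfrak h$ be $C^2$ in $\omega$ on the supports of the $\zeta(\cdot-\nu)$, uniformly in $n$. Put $a_f=\int\dd\omega\,\dd n\,f\,e^{i\omega n\cdot X}a(\omega,n)$. Then
\begin{equation}\label{eq:abs}
 a_f\Phi(t)=\lambda\sum_\nu\int\dd\omega\,\dd n\,\frac{f\,e^{i\omega n\cdot X}G_\nu(\omega,n)}{\nu-\omega+i0}\,\Phi(t)+\OO\big(\lambda^2+\lambda\langle t\rangle^{-1}\big).
\end{equation}
In particular, $a_f\Phi(t)=\OO(\lambda)$.
\end{lemma}

\begin{proof}
Commute $a(\omega,n)$ through $e^{-itH_0}\widehat I$ in \eqref{eq:PhiI}, use \eqref{eq:markov}, and substitute $\sigma=\tau-\lambda^2r$. This gives
\[
 a_f\Phi(t)=\lambda\sum_\nu\int\dd n\int_0^t\dd r\;c_\xi(r,X)\,\Phi_\xi(t,r),
\]
where
\begin{align*}
 c_\xi(r,X)&=\frac1{\sqrt{2\pi}}\int\dd\omega\,f(\omega,n)\,\zeta(\omega-\nu)\,e^{i\omega n\cdot X}e^{i(\nu-\omega)r},\\
 \Phi_\xi(t,r)&=e^{-i\nu t}e^{-itH_0}\,\widehat I\,\VV(\tau,\sigma)L_\xi\phi(\sigma).
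\end{align*}
After two integrations by parts, every $X$-derivative of $c_\xi$ is bounded by $C\langle X\rangle^2\langle r\rangle^{-2}$. The weight $\langle X\rangle^2$ is absorbed by the norms $\|\cdot\|_q$. Moreover, by \eqref{eq:markov} and Lemma~\ref{lem:dyson},
\[
 \VV(\tau,\sigma)L_\xi\phi(\sigma)-L_\xi\phi(\tau)=(\VV(\tau,\sigma)-1)L_\xi\phi(\sigma)-L_\xi(\VV(\tau,\sigma)-1)\phi(\sigma)=\OO(\lambda\sqrt r).
\]
Hence $\Phi_\xi(t,r)=L_\xi\Phi(t)+\OO(\lambda\sqrt r)$. Since $\sqrt r\langle r\rangle^{-2}$ is integrable, the remainder contributes $\OO(\lambda^2)$. Extending the $r$-integral in the main term to $[0,\infty)$ costs $\OO(\lambda\langle t\rangle^{-1})$. Finally, $\int_0^\infty\dd r\,e^{i(\nu-\omega)r}=i(\nu-\omega+i0)^{-1}$, which gives \eqref{eq:abs}.
\end{proof}

\subsection{Dressing and norm approximation}

A \emph{monomial} of degree $m\in\{0,1,2\}$ and frequency $\varpi\in\R$ is an operator
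\[
 Y=e^{-i\varpi t}\int\mathsf Y(\omega_1,n_1,\dots,\omega_m,n_m;X)\,\Pi\prod_{i=1}^ma^\dagger(\omega_i,n_i)\,\dd\omega_i\,\dd n_i .
\]
Its kernel $\mathsf Y$ maps $\operatorname{Ran}\Pi$ to $\mathscr H_{\rm int}$ and vanishes outside a fixed bounded set of frequencies. We say that $Y$ has \emph{size} $r$ if, for every $q$ and every multi-index $\beta$, the function
\[
 \sup_X\,\langle X\rangle^{-1}\big\|\langle y\rangle^q(1-\Delta_{\rm int})\,\partial_X^\beta\mathsf Y\big\|
\]
of the photon variables has $L^2$ norm at most $Cr$. The standard bound
\begin{equation}\label{eq:N}
 \|a^\dagger(G')\Psi\|\le\Big(\int\dd\omega\,\dd n\,\|G'(\omega,n)\|^2\Big)^{1/2}\big\|(1+\mathcal N)^{1/2}\Psi\big\|
\end{equation}
shows that a monomial of size $r$ maps $\OO(r')$ to $\OO(rr')$. We use the same terminology for finite sums of monomials.

Let $\mathfrak DY=i\partial_tY-[H_0,Y]$, and let $R_\eta Y$ be the monomial with kernel
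\[
 \sum_a\big(\varpi+E_a-h-\omega_1-\dots-\omega_m+i\eta\big)^{-1}\,\mathsf Y\,\Pi_a .
\]
Then
\begin{equation}\label{eq:hom}
 \mathfrak DR_\eta Y=Y-i\eta R_\eta Y .
\end{equation}
For the operators $W$ of Lemma~\ref{lem:exp}, let $W^+$ be the sum of monomials obtained from $W\Pi$ by replacing $A$ by its creation part. The first correctors are
\[
 T_1=R_0\big(W_1^+-a^\dagger(\Gr)\big),\qquad T_{\rm s}=i\,d\cdot A_0(X)\,\Pi,\qquad T_{\rm m}=R_\lambda W_{\rm m}^+ .
\]
Note that $\mathfrak DT_{\rm s}=W_{\rm s}\Pi$.

\begin{lemma}\label{lem:size}\mbox{}\\
The operators $T_1$ and $T_{\rm s}$ have size $1$, and $T_{\rm m}$ has size $\lambda^{-1/2}$.
\end{lemma}

\begin{proof}
For $T_{\rm s}$ and for the terms of degree zero, this follows from Lemma~\ref{lem:CT} and the first condition in \eqref{A2}. The term of degree one in $T_1$ has the kernel
\[
 \mathsf F=\sum_a(E_a-h-\omega)^{-1}(G-\Gr)\Pi_a .
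\]
Its part in $\operatorname{Ran}(1-\Pi)$ is bounded by Lemma~\ref{lem:CT}, because $E_a-\omega\le E_{a_*}$. Consider the blocks $\Pi_b\mathsf F\Pi_a$. If $b>a$, the denominator stays away from zero. If $b=a$, the numerator vanishes by \eqref{eq:Gres}; this is why no infrared cut-off is needed. If $b<a$, then by \eqref{eq:Gres} the numerator vanishes at the zero $\omega=E_a-E_b$ of the denominator, and it is smooth there. The quotient and its $X$-derivatives are thus bounded by $C\langle X\rangle$.

In the same way, the kernel of degree one in $T_{\rm m}$ is bounded, in the norms defining the size, by $C\big(1+\sum_{a,b}|E_a-E_b-\omega+i\lambda|^{-1}\big)$. On a bounded interval this has $L^2$ norm $O(\lambda^{-1/2})$.
\end{proof}

The second order terms involve the level shift operator
\begin{equation}\label{eq:Sigma}
 \Sigma=\sum_a\int\dd\omega\,\dd n\;G^*\frac1{E_a-h-\omega+i0}\,G\,\Pi_a=\int\dd\omega\,\dd n\,\Big(G^*\mathsf F+\sum_\nu\frac{G^*G_\nu}{\nu-\omega+i0}\Big),
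\end{equation}
which does not depend on $X$, and the constant $c_0=\frac\kappa2\int\dd\omega\,\dd n\,g^2$. We collect them in
\begin{equation}\label{eq:Y}
 Y_2=W_1^+T_1+W_2^++\Sigma+c_0\Pi-T_1a^\dagger(\Gr)-\Big(\widehat K-\frac{P^2}{2M}\Big)\Pi,
\end{equation}
and set $T_2=R_\eta Y_2$. The operator $Y_2$ is a finite sum of monomials with kernels bounded by $C\langle X\rangle$. By Lemma~\ref{lem:CT}, for fixed $\eta>0$ the operator $T_2$ has size $C_\eta$. The generator $K$ was chosen so that $Y_2$ has no resonant part, in the following sense.

\begin{lemma}[Absence of secular terms]\label{lem:secular}\mbox{}\\
We have $\displaystyle\lim_{\eta\to0}\limsup_{\alpha\to0}\,\sup_{t,z}\|\eta T_2\Phi(t)\|=0$.
\end{lemma}

\begin{proof}
Consider one monomial of $Y_2$. By \eqref{eq:N}, it suffices to show that, for each $a$,
\[
 \sup_{X,z}\,\langle X\rangle^{-1}\Big\|\eta\Big(\varpi+E_a-h-\sum_i\omega_i+i\eta\Big)^{-1}\mathsf Y\,\Pi_a\Big\|
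\]
tends to zero in $L^2$ of the photon variables. This function is uniformly bounded and has bounded support, so convergence almost everywhere is enough. For almost all photon variables, $\mathsf Y$ is a finite sum of finite rank operators multiplied by bounded scalar functions of $X$ and $z$. As $\alpha\to0$, the operators converge in norm, and the functions converge uniformly after multiplication by $\langle X\rangle^{-1}$. We may therefore set $\alpha=0$. As $\eta\to0$, the operator $i\eta(E-h_0+i\eta)^{-1}$ converges strongly to $\mathbf 1_{\{E\}}(h_0)$. It remains to show that, almost everywhere,
\begin{equation}\label{eq:nores}
 \mathbf 1_{\{\varpi+E_a-\sum_i\omega_i\}}(h_0)\,\mathsf Y\,\Pi_a=0 .
\end{equation}
In degrees one and two this holds because $h_0$ has countably many eigenvalues. In degree zero we group the terms as follows.

\emph{Oscillating products of trapping beams.} Here $\varpi=\pm\omega\pm\omega'\ne0$, and the projection in \eqref{eq:nores} vanishes by \eqref{A2}.

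\emph{Resonant beams.} By \eqref{A2}, the projection is zero or is some $\Pi_b$ with $E_b-E_a=\pm\nu_l$. For the upper sign, the term $-J\cdot\cA^{\rm res}$ of $W_2^+$ contributes
\[
 -\frac{z_l}{2i\nu_l}e^{ik_l\cdot X}\,\Pi_b\,(u_l\cdot J)\,\Pi_a=-\frac{z_l}2e^{ik_l\cdot X}\,\Pi_b\,(u_l\cdot d)\,\Pi_a .
\]
This is cancelled by the term of $\widehat K$ belonging to beam $l$, which also has frequency $\omega_l$. The lower sign gives the adjoint identity.

\emph{Time independent terms.} We must compute their diagonal blocks $\Pi_a\cdot\Pi_a$. Put $h_a=h-E_a$ and $\EE=\EE_\omega(X)$. A trapping frequency $\omega$ contributes, through $W_2^+$ and $W_1^+T_1$,
\[
 \frac1{4\omega^2}\Pi_a\Big[\kappa|\EE|^2-(J\cdot\overline\EE)\frac1{h_a-\omega}(J\cdot\EE)-(J\cdot\EE)\frac1{h_a+\omega}(J\cdot\overline\EE)\Big]\Pi_a .
\]
Insert $J\Pi_a=ih_ad\,\Pi_a$, its adjoint, and
\[
 \frac{h_a^2}{h_a\mp\omega}=h_a\pm\omega+\frac{\omega^2}{h_a\mp\omega}.
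\]
The terms with $h_a$ cancel $\kappa|\EE|^2$, by the double commutator in \eqref{eq:kin}. The terms with $\pm\omega$ cancel each other. What remains, summed over $\omega$, is $\Pi_aV_z\Pi_a$.

In the term $-\sum_je_j\,\partial_kA_{0,i}\,y_{j,k}v_{j,i}$ of $W_2^+$, the part of $y_{j,k}v_{j,i}$ that is symmetric in $i,k$ equals $\frac i2[h,y_{j,k}y_{j,i}]$ plus a multiple of $\delta_{ik}$. The commutator has no diagonal blocks, and $\operatorname{div}A_0=0$. The antisymmetric part gives $-B\cdot\mathfrak m$.

Finally, $\int\dd n\,\ev_n\otimes\ev_n=\frac{8\pi}3$ and $(x+i0)^{-1}=\mathrm{p.v.}\,x^{-1}-i\pi\delta(x)$ give
\[
 \sum_a\Pi_a(\Sigma+c_0)\Pi_a=\Lambda-\frac{2i}3\sum_\nu\nu^3D_\nu^*\cdot D_\nu=\Lambda-\frac i2\sum_\nu\int\dd n\,L_\nu(n)^*L_\nu(n).
\]
The three contributions add up to the time independent part of $\widehat K-P^2/2M$, which is subtracted in \eqref{eq:Y}. This proves \eqref{eq:nores}.
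\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Fix $\eta>0$, and put
\[
 T=\lambda T_1+\alpha^2T_{\rm s}+\lambda\alpha T_{\rm m}+\lambda^2T_2,\qquad\Psi^{\rm app}=(1+T)\Phi .
\]
By Lemma~\ref{lem:size}, $T-\lambda T_1$ has size $C_\eta\lambda\alpha^{1/4}$. In particular, $\Psi^{\rm app}=\Phi+\OO(C_\eta\lambda)$. This vector lies in the domain of $H$ and is continuously differentiable in $t$.

We compute its defect from \eqref{eq:tri}, Lemma~\ref{lem:exp} and the identity $(i\partial_t-H_0)T\Phi=(\mathfrak DT)\Phi+T(i\partial_t-H_0)\Phi$. Every product of a part of $T$ with a perturbation is $O(C_\eta\lambda^2\alpha^{1/4})$, except for $\lambda^2W_1T_1\Phi$ and $\lambda^2T_1a^\dagger(\Gr)\Phi$. Therefore
\begin{multline}\label{eq:defect}
 \big(i\partial_t-H(f_z,t)\big)\Psi^{\rm app}=\lambda\big(\mathfrak DT_1+a^\dagger(\Gr)-W_1\big)\Phi+\lambda\alpha\big(\mathfrak DT_{\rm m}-W_{\rm m}\big)\Phi\\
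 +\lambda^2\Big(\mathfrak DT_2+T_1a^\dagger(\Gr)+\widehat K-\frac{P^2}{2M}-W_2-W_1T_1\Big)\Phi+O(C_\eta\lambda^2\alpha^{1/4}),
\end{multline}
where we have used $\mathfrak DT_{\rm s}=W_{\rm s}\Pi$.

By \eqref{eq:hom}, the first term equals $-\lambda\,a(G)\Phi$. The operator $a(G)$ is a sum of three operators $a_f$ multiplied by components of $J$. By Lemma~\ref{lem:abs}, the first term is thus
\[
 -\lambda^2\sum_\nu\int\dd\omega\,\dd n\,\frac{G^*G_\nu}{\nu-\omega+i0}\,\Phi+O\big(\lambda^3+\lambda^2\langle t\rangle^{-1}\big).
\]

In the second term, $(\mathfrak DT_{\rm m}-W_{\rm m}^+)\Phi=-i\lambda T_{\rm m}\Phi=O(\lambda^{1/2})$. The annihilation part of $W_{\rm m}$ contributes $O(\lambda)$, by Lemma~\ref{lem:abs}. The second term is therefore $O(\lambda^{3/2}\alpha)=O(\lambda^2\alpha^{1/4})$.

In the third term we move all annihilation operators to the right. They are of the form $a_f$ and commute with functions of $X$ and with internal operators. Hence Lemma~\ref{lem:abs} gives
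\[
 W_2\Phi=(W_2^++c_0)\Phi+O(\lambda),\qquad W_1T_1\Phi=\Big(W_1^+T_1+\int\dd\omega\,\dd n\,G^*\mathsf F\Big)\Phi+O(\lambda).
\]

We insert these identities in \eqref{eq:defect} and use \eqref{eq:Sigma} and \eqref{eq:Y}. The terms of order $\lambda^2$ combine to $\lambda^2(\mathfrak DT_2-Y_2)\Phi=-i\lambda^2\eta T_2\Phi$, so that
\[
 \big\|\big(i\partial_t-H(f_z,t)\big)\Psi^{\rm app}\big\|\le\lambda^2\big(\|\eta T_2\Phi\|+C_\eta\alpha^{1/4}+C\langle t\rangle^{-1}\big).
\]
By \eqref{eq:shift} and Duhamel's formula, the norm in Theorem~\ref{thm:norm} is at most
\[
 \|\psi-\Pi\psi\|+\tau_0\sup_{t,z}\|\eta T_2\Phi\|+C_\eta\alpha^{1/4}+C\lambda^2|\log\lambda| .
\]
We let $\alpha\to0$ and then $\eta\to0$, and apply Lemma~\ref{lem:secular}.
\end{proof}

\subsection{Quasi-classical limit}

By linearity and density, it suffices to prove Theorem~\ref{thm:master} for $\gamma=|\psi\rangle\langle\psi|$ with $\psi$ of Schwartz class in $X$. Let $\gamma^\alpha_z(\tau)$ be the state $\gamma^\alpha(\tau)$ obtained when the field starts in $\Xi(z)$.

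\begin{proposition}[Reduction to coherent states]\label{pro:coh}\mbox{}\\
Under \eqref{A3}, $\ \sup_{\tau\le\tau_0}\big\|\gamma^\alpha(\tau)-\int\dd\mu_\alpha(z)\,\gamma_z^\alpha(\tau)\big\|_{\rm tr}\le C\alpha^{3/2}$.
\end{proposition}

\begin{proof}
Let $H_{\rm kin}$ be the first sum in \eqref{eq:H}. Let $k_z(t)$ be its expectation in $e^{-itH}\psi\otimes\Xi(z)$, for arbitrary $z\in\C^\ell$. We first bound $k_z$. Let $e_z(t)$ be the expectation of $H(f_z,t)$ in the displaced vector $\WW(e^{-it\omega}f_z)^*e^{-itH}\psi\otimes\Xi(z)$. The diamagnetic and Hardy inequalities for the electrons give $k_z\le2e_z+C$. By \eqref{eq:shift}, $\dot e_z$ is the expectation of $\partial_tH(f_z,t)$, so that $|\dot e_z|\le C|z|\,k_z^{1/2}$. Since $e_z(0)\le C(1+|z|^2)$, it follows that
\begin{equation}\label{eq:apriori}
 k_z(t)\le C(1+|z|^2)(1+t)^2 .
\end{equation}

Let $w\in\C^\ell$ be random with density $\pi^{-\ell}e^{-|w|^2}$, and let $f=\sum_lw_lf_l$. We use the standard identity
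\begin{equation}\label{eq:husimi}
 \mathbb E\,\WW(f)\varrho_\alpha\WW(f)^*=\int\dd\mu_\alpha(z)\,|\Xi(z)\rangle\langle\Xi(z)| .
\end{equation}
It is immediate when $\varrho_\alpha$ is a coherent projection, and these projections span a dense subspace of the trace class.

Let $\Xi$ be a normalized eigenvector of $\varrho_\alpha$ with non-zero eigenvalue, and let $\Psi_w(t)=e^{-itH}\psi\otimes\WW(f)\Xi$. The vector $\WW(e^{-it\omega}f)^*\Psi_w(t)$ has the same partial trace as $\Psi_w(t)$. It starts from $\Psi_0(0)$ and evolves with $H(f,t)$. Expand $H-H(f,t)$ in $\cA_f$, and note that $|\cA_f|\le C|w|\alpha^{15/2}$. Duhamel's formula then gives
\[
 \big\|\WW(e^{-it\omega}f)^*\Psi_w(t)-\Psi_0(t)\big\|\le C\alpha^{15/2}\int_0^t\dd t'\,\big(|w|\,\|H_{\rm kin}^{1/2}\Psi_w(t')\|+|w|^2\big).
\]
This holds first when $\Xi$ has finitely many photons, and then on the domain of $\mathcal N^{1/2}$ by approximation. We average over $w$ and over the spectral decomposition of $\varrho_\alpha$. By \eqref{eq:husimi}, the average of $\|H_{\rm kin}^{1/2}\Psi_w(t')\|^2$ is $\int\dd\mu_\alpha\,k_z(t')$. By the Cauchy--Schwarz inequality, \eqref{eq:apriori} and \eqref{A3}, the average of the right side is at most $C\alpha^{15/2}(1+t)^2\le C\alpha^{3/2}$. Taking partial traces and using \eqref{eq:husimi} once more proves the claim.
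\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:master}]
As $\alpha\to0$, the operators $L_\xi$ and $K-P^2/2M$ stay bounded and converge strongly. By dominated convergence in the series defining $\phi$, the vector $\phi(\tau)$ converges to its value at $\alpha=0$, uniformly for $(\tau,z)$ in compact sets. These limit vectors form a compact set, and their partial traces are the $\gamma_z(\tau)$.

Since $\widehat I$ is a contraction, the difference of the partial traces of $|\phi\rangle\langle\phi|$ and $|\widehat I\phi\rangle\langle\widehat I\phi|$ is a positive operator. Its trace is $\|\phi\|^2-\|\widehat I\phi\|^2$, which tends to zero uniformly on compact sets of vectors. Theorem~\ref{thm:norm} and \eqref{eq:PhiI} now show that $\gamma_z^\alpha(\tau)\to\gamma_z(\tau)$ in trace norm, locally uniformly in $(\tau,z)$.

The measures $\mu_\alpha$ are tight, and $\gamma_z(\tau)$ is bounded and jointly continuous. Hence $\int\dd\mu_\alpha\,\gamma_z^\alpha(\tau)\to\int\dd\mu\,\gamma_z(\tau)$ uniformly for $\tau\le\tau_0$. Proposition~\ref{pro:coh} completes the proof.
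\end{proof}

\subsection{Magneto-optical trap: kinetic limit}

By Theorem~\ref{thm:master}, the innermost limit in \eqref{eq:mot} is given by \eqref{eq:master}. The state $2s$ decouples by parity, so the internal space is $\C\oplus\C^3$. We pass to the frame rotating with the common detuning $\delta_l$ and drop a constant. This does not affect observables of the center of mass, and it gives
\[
 K=\begin{pmatrix}\mathcal T&s\,\mathcal C^*\\ s\,\mathcal C&\mathcal T+Z(s^2X)\end{pmatrix},\qquad L(n)=\sqrt{\frac{3\Gamma}{8\pi}}\,e^{-i\nu n\cdot X}\begin{pmatrix}0&\ev_n^{\,T}\\0&0\end{pmatrix},
\]
where
\[
 \mathcal T=\frac{P^2}{2M},\qquad\mathcal C=\sum_le^{ik_l\cdot X}u_l,\qquad Z(x)=|\delta|+b(x/M)\cdot\mathbf S-\frac{i\Gamma}2 .
\]
We write $\langle Q\rangle_\theta=\tr[\gamma_z(\theta/s^2)Q]$. If $Q$ and $[\mathcal T,Q]$ are bounded, then
\begin{equation}\label{eq:heis}
 s^2\partial_\theta\langle Q\rangle_\theta=\langle\mathcal LQ\rangle_\theta,\qquad\mathcal LQ=i(K^*Q-QK)+\int\dd n\,L(n)^*QL(n).
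\end{equation}

In this subsection $M$ is fixed. Let $\Op f=f^{\rm W}(s^2X,P)$. We use three facts of the semiclassical calculus \cite{Zwo}, for symbols that are bounded with all derivatives: $\Op f\Op f'=\Op(ff')+O(s^2)$, $\|\Op f\|\le\sup|f|+o(1)$, and $\Op f\ge-Cs^2$ if $f\ge0$. For $c\in C_c^\infty(\R^6)$ and $\qv\in\R^3$, a direct computation gives
\begin{equation}\label{eq:comm}
 i[\mathcal T,\Op c]=\frac{s^2}M\Op(p\cdot\nabla_xc),\qquad[\mathcal T,e^{i\qv\cdot X}\Op c]=e^{i\qv\cdot X}\Op(\Delta_\qv c)+O(s^2),
\end{equation}
where $\Delta_\qv(p)=(|p+\qv|^2-|p|^2)/2M$.

Let $w_l(x,p)=(\Delta_{k_l}(p)+Z(x))^{-1}u_l$, and define
\begin{equation}\label{eq:boltz}
 \GG_Mf=\frac pM\cdot\nabla_xf+\frac{3\Gamma}{8\pi}\sum_l\int\dd n\,|\ev_n\cdot w_l|^2\big(f(x,p+k_l-\nu n)-f(x,p)\big).
\end{equation}
This is free transport perturbed by jumps with smooth bounded rates. Its closure generates a Markov semigroup on $C_0(\R^6)$, with core $C_c^\infty(\R^6)$. Let $m_0$ be the product of the point mass at $x=\sqrt M\mathsf x_0$ and the measure $|\hat\psi_0(p-\sqrt M\mathsf p_0)|^2\dd p$.

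\begin{proposition}[Linear Boltzmann equation]\label{pro:kin}\mbox{}\\
For $f\in C_c^\infty(\R^6)$ and $\theta\ge0$, $\ \lim_{s\to0}\langle\Op f\rangle_\theta=\int\dd m_0\,e^{\theta\GG_M}f$.
\end{proposition}

\begin{proof}
\emph{Step 1: the excited population.} Let $n_{\rm e}(\theta)$ be the probability of the $2p$ level. By \eqref{eq:heis} and $\|\mathcal C\|\le6$, we have $s^2\dot n_{\rm e}\le-\Gamma n_{\rm e}+12s\sqrt{n_{\rm e}}$. Since $n_{\rm e}(0)=0$, it follows that $n_{\rm e}\le Cs^2$. In any expectation, an excited block therefore gains a factor $s^2$, and an off-diagonal block gains a factor $s$.

\emph{Step 2: interference between the beams.} Let $\qv\in\nu\mathbb Z^3\setminus\{0\}$ and $c\in C_c^\infty(\R^6)$, and put $Q_c=(e^{i\qv\cdot X}\Op c)\oplus0$. We claim that
\begin{equation}\label{eq:interf}
 \lim_{s\to0}\int_0^\theta\dd\theta'\,\langle Q_c\rangle_{\theta'}=0 .
\end{equation}
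By \eqref{eq:comm} and Step 1, $\langle\mathcal LQ_c\rangle=i\langle Q_{\Delta_\qv c}\rangle+O(s^2)$. Integrating \eqref{eq:heis} proves \eqref{eq:interf} for every symbol that vanishes near the plane $\Delta_\qv=0$.

We must show that the momentum does not concentrate on this plane. Let $0\le\vartheta_0\le1$ be smooth and $1$-periodic, equal to $1$ near $\mathbb Z$ and supported within distance $\epsilon$ of $\mathbb Z$. Put
\[
 \vartheta(p)=\vartheta_0\big((2\qv\cdot p+\qv^2)/\nu^2\big).
\]
Since $2\qv\cdot k_l/\nu^2\in\mathbb Z$, the operator $\vartheta(P)$ commutes with $\mathcal C$, as well as with $\mathcal T$. Hence $\mathcal L\vartheta(P)^2$ has only an excited block. Up to $O_\epsilon(s^2)$, this block is bounded above by $C\sup_p\int\dd n\,\vartheta(p-\nu n)^2$. The last quantity is at most $C\epsilon$, because $\qv\cdot n$ is uniformly distributed on $[-|\qv|,|\qv|]$. By Step 1,
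\[
 \langle\vartheta(P)^2\rangle_\theta\le\int\dd m_0\,\vartheta^2+C\theta\big(\epsilon+O_\epsilon(s^2)\big).
\]
Now write $c=c(1-\vartheta)+c\vartheta$. The first part satisfies \eqref{eq:interf}. For the second,
\[
 |\langle Q_{c\vartheta}\rangle|\le C\langle\vartheta(P)^2\rangle^{1/2}+O_\epsilon(s^2).
\]
The momentum marginal of $m_0$ is absolutely continuous. Letting $s\to0$ and then $\epsilon\to0$ therefore gives \eqref{eq:interf}.

\emph{Step 3: a corrected observable.} We may take $f$ real. Define the Hermitian matrix symbols
\[
 f^\sharp(x,p)=\frac{3\Gamma}{8\pi}\int\dd n\,\ev_n\otimes\ev_n\,f(x,p-\nu n),\qquad f_{\rm e}=\int_0^\infty\dd r\,e^{irZ^*}f^\sharp e^{-irZ}.
\]
They satisfy $i(f_{\rm e}Z-Z^*f_{\rm e})=f^\sharp$. Put
\[
 \varphi_l(x,p)=f_{\rm e}(x,p+k_l)-f(x,p),\qquad\mathcal Y=\sum_le^{ik_l\cdot X}\Op\big((\Delta_{k_l}+Z^*)^{-1}\varphi_lu_l\big),
\]
and
\[
 Q=\begin{pmatrix}\Op f&s\mathcal Y^*\\ s\mathcal Y&\Op f_{\rm e}\end{pmatrix}.
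\]
All these symbols are in $C_c^\infty$, and $\langle Q\rangle=\langle\Op f\rangle+O(s^2)$ by Step 1. We compute $\mathcal LQ$ with \eqref{eq:comm}. Its excited block is
\[
 \Op\big(i(Z^*f_{\rm e}-f_{\rm e}Z)+f^\sharp\big)+O(s^2)=O(s^2).
\]
Its lower left block is
\[
 is\big([\mathcal T,\mathcal Y]+Z^*\mathcal Y+\mathcal C\Op f-(\Op f_{\rm e})\,\mathcal C\big)=O(s^3).
\]
Its ground state block is $s^2\big(\Op(p\cdot\nabla_xf/M)+i\,\mathcal C^*\mathcal Y-i\,\mathcal Y^*\mathcal C\big)$. In the last two products, the terms involving two different beams are of the type treated in Step 2, or are adjoints of such terms. Since $u_l=(\Delta_{k_l}+Z)w_l$, the terms involving beam $l$ twice have the symbol
\[
 i\langle w_l,\varphi_lu_l\rangle+\text{c.c.}=\big\langle w_l,i(\varphi_lZ-Z^*\varphi_l)w_l\big\rangle=\big\langle w_l,f^\sharp(x,p+k_l)w_l\big\rangle-\Gamma|w_l|^2f .
\]
This is the $l$-th jump term of \eqref{eq:boltz}. By \eqref{eq:heis} and Steps 1 and 2,
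\begin{equation}\label{eq:weak}
 \langle\Op f\rangle_\theta-\langle\Op f\rangle_0=\int_0^\theta\dd\theta'\,\langle\Op\GG_Mf\rangle_{\theta'}+o(1).
\end{equation}

\emph{Step 4: the limit.} By Step 3, $\langle Q\rangle_\theta$ is Lipschitz in $\theta$, uniformly in $s$. Every sequence $s\to0$ thus has a subsequence along which $\langle\Op f\rangle_\theta\to\int\dd m_\theta\,f$ for all $f$ and $\theta$. The $m_\theta$ are positive measures of mass at most one, and at $\theta=0$ we recover $m_0$. They satisfy \eqref{eq:weak} without error, first on the core $C_c^\infty$ and then on the domain of the generator. For $f$ in this domain, $\theta'\mapsto\int\dd m_{\theta'}\,e^{(\theta-\theta')\GG_M}f$ is therefore constant. This identifies the limit independently of the subsequence.
\end{proof}

\subsection{Magneto-optical trap: Doppler temperature}

\begin{proof}[Proof of Theorem~\ref{thm:mot}]
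We apply Proposition~\ref{pro:kin} with $x=\sqrt M\,\mathsf x$, $p=\sqrt M\,\mathsf p$ and $\theta=M\mathsf t$. In these variables $m_0$ converges to the point mass at $(\mathsf x_0,\mathsf p_0)$. The generator $M\GG_M$ consists of the transport term $\mathsf p\cdot\nabla_{\mathsf x}$ and of jumps $\mathsf p\to\mathsf p+M^{-1/2}(k_l-\nu n)$. Beam $l$ causes jumps at the total rate $M\Gamma|w_l|^2$.

Let $r(u)=\Gamma/(u^2+\Gamma^2/4)$, $r_0=r(|\delta|)$ and $r_1=r'(|\delta|)<0$. For the beam with $n_l=\pm\hat x_i$, \eqref{eq:beams} gives $\langle u_l,\mathbf Su_l\rangle=\pm\operatorname{sgn}(\beta_i)\hat x_i$. Hence, uniformly on compact sets,
\begin{align*}
 \Gamma|w_l|^2&=\Big\langle u_l,\ r\Big(|\delta|+\frac{k_l\cdot\mathsf p}{\sqrt M}+\frac{\nu^2}{2M}+b\Big(\frac{\mathsf x}{\sqrt M}\Big)\cdot\mathbf S\Big)u_l\Big\rangle\\
 &=r_0\pm\frac{r_1}{\sqrt M}\big(\nu\mathsf p_i+|\beta_i|\mathsf x_i\big)+O(M^{-1}).
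\end{align*}
After summing over polarizations, the distribution of the emission direction $n$ is even. The drift is therefore $\sqrt M\sum_l\Gamma|w_l|^2k_l$. Its $i$-th component converges to $2\nu r_1(\nu\mathsf p_i+|\beta_i|\mathsf x_i)$.

For the second moments, note that $\sum_lk_l\otimes k_l=2\nu^2$. In the limit $w_l$ is proportional to $u_l$. The mean of $n\otimes n$ for beam $l$ then has trace one, is symmetric about the axis of the beam, and has the same eigenvalues for all six beams. These means add up to twice the identity. The diffusion term is thus $\frac12r_0(2\nu^2+2\nu^2)\Delta_{\mathsf p}$, and the third moments contribute $O(M^{-1/2})$.

By \eqref{eq:doppler}, $\varkappa=2\nu^2|r_1|$ and $\Theta=r_0/|r_1|$. We conclude that, for $F\in C_c^\infty(\R^6)$ and uniformly on $\R^6$,
\[
 M\GG_MF\longrightarrow\GG F:=\mathsf p\cdot\nabla_{\mathsf x}F-(\nabla U+\varkappa\mathsf p)\cdot\nabla_{\mathsf p}F+\varkappa\Theta\,\Delta_{\mathsf p}F .
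\]
This is the generator of \eqref{eq:langevin}. Its semigroup is a Gaussian convolution composed with an invertible linear map. It preserves the Schwartz space, so $C_c^\infty$ is a core on $C_0(\R^6)$. By the Trotter--Kato theorem \cite[Theorem 1.6.1]{EK}, contraction semigroups converge strongly if their generators converge on a core of the limit. This proves \eqref{eq:mot}.

Since $\varkappa>0$ and $U$ is positive definite, the drift matrix of \eqref{eq:langevin} has its spectrum in the open left half-plane. The law of the process thus converges to the unique invariant probability measure. Substitution shows that $\exp(-(\mathsf p^2/2+U)/\Theta)$ is annihilated by $\GG^*$, which identifies this measure.
\end{proof}

\appendix
\section{Atomic and Fock space estimates}

We collect here the two standard estimates used above. The first is the Combes--Thomas bound \cite{CT}, uniformly in the nuclear mass.

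\begin{lemma}[Weighted resolvent bounds]\label{lem:CT}\mbox{}\\
For every $q$, the following operators are bounded from $L^2$ to $H^2$, uniformly for small $\alpha$:
\[
 \langle y\rangle^q\Pi_a,\qquad\langle y\rangle^q(h-E)^{-1}\langle y\rangle^{-q},\qquad\langle y\rangle^q(h-E')^{-1}(1-\Pi)\langle y\rangle^{-q}.
\]
The bounds are uniform for $E$ in compact subsets of the resolvent set $\rho(h_0)$, and for $E'$ in compact subsets of $\rho(h_0)\cup\{E_0,\dots,E_{a_*}\}$.
\end{lemma}

\begin{proof}
Conjugating $h$ by $(1+\epsilon\langle y\rangle)^q$ gives $h_0+O(\alpha+\epsilon)$ as a map $H^2\to L^2$. For small $\epsilon$, a Neumann series proves the second bound. Cauchy's formula on small circles around the $E_a$ gives the third bound, and the same bound for $\langle y\rangle^q\Pi_a\langle y\rangle^{-q}$. Discrete eigenfunctions of $h_0$ decay exponentially, and $\Pi_a$ maps the eigenspace of $h_0$ onto $\operatorname{Ran}\Pi_a$ with a uniformly bounded inverse. This gives the first bound.
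\end{proof}

\begin{lemma}[Regularity of the jump evolution]\label{lem:dyson}\mbox{}\\
For $0\le\sigma\le\tau\le\tau_0$ and every $q$,
\[
 \|\VV(\tau,\sigma)u\|_q\le C_q\|u\|_q,\qquad\|(\VV(\tau,\sigma)-1)u\|_q\le C_q\sqrt{\tau-\sigma}\,\|u\|_{q+2}.
\]
\end{lemma}

\begin{proof}
The free propagator is bounded in $\|\cdot\|_q$ on bounded time intervals. So are $L_\xi$ and $K-P^2/2M$, which are multiplications by matrices with bounded derivatives of all orders. Hence $\UU(\tau,\sigma)$ is bounded in $\|\cdot\|_q$, and $\|(\UU(\tau,\sigma)-1)u\|_q\le C(\tau-\sigma)\|u\|_{q+2}$. The parts of $\VV(\tau,\sigma)u$ with different numbers $m$ of adjoined points are orthogonal. The $m$-th part has squared norm at most
\[
 (1+m)^q\,C^{m+1}\,\frac{(\tau-\sigma)^m}{m!}\,\|u\|_q^2 .
\]
Summing over $m\ge0$ gives the first estimate. Summing over $m\ge1$ and adding the bound on $\UU-1$ gives the second.
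\end{proof}

\end{document}
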